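\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rd}{\operatorname{rd}}

\title[Almost maximal orders]{Almost maximal orders in all but finitely many number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $n$ be a prime. We show that all but finitely many number fields $K$ of degree $n$ have the following property: every $\alpha\in K$ without a rational power has almost maximal order in $\F_{p^n}^*$ for a set of inert primes $p$ of positive upper density. The same holds for all other splitting types, and for $S_n$- and $A_n$-fields of any degree $n\ge5$. We also show that the unit group of any abelian field has almost maximal image modulo a positive proportion of the split primes. For all but finitely many totally real $S_n$-fields of a given odd degree, the ray class field modulo $p$ is as small as possible infinitely often. As applications, we obtain equidistribution of linear recurrences, and show that the Fibonacci sequence has period $2(p+1)$ modulo a positive proportion of primes. GRH is not assumed. We use two recent theorems, on zeros of Dedekind zeta functions and on multiplicative functions at shifted primes.
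\end{abstract}
\maketitle

\section{Introduction}

Artin conjectured that an integer $a$ which is neither $-1$ nor a square generates $\F_p^*$ for a positive proportion of primes $p$. Hooley \cite{hooley} deduced this from the generalized Riemann hypothesis (GRH). Without GRH, Gupta and Murty \cite{gm} and Heath-Brown \cite{hb} obtained infinitely many such primes for all bases outside a small, unidentified set. Infinitude for every base was proved only recently \cite{oai-artin}, by combining a zero-free strip for Hecke $L$-functions with a construction of primes for which the factorization of $p-1$ is under control.

An algebraic number $\alpha$ has reductions in fields $\F_{p^k}$ with $k\le\deg(\alpha)$. Barring multiplicative relations between its conjugates, one expects a reduction of degree $k$ to have order comparable to $p^k$. Roskam \cite{roskam-quad} treated quadratic $\alpha$ under GRH. He also showed in \cite{roskam-rec} that the corresponding statement for inert primes of higher degree has consequences for linear recurrences.

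For $k\ge3$ the problem is open even under GRH. The Chebotarev density theorem controls the prime factors of $p^k-1$ up to about $\sqrt p$, while these factors may be as large as $p^{k-1}$. The closest earlier work is that of J\"arviniemi \cite{jarviniemi}. Assuming GRH, he showed that among many independent algebraic numbers, one usually has order at least $p^{2+\epsilon}$, $p^{3+\epsilon}$ or $p^{4+\epsilon}$ when $k=3$, $4$ or $6$, respectively. He reached orders $\gg p^k$ only under the additional hypothesis that $p^k-1$ is often free of large prime factors \cite[Theorem 3.9]{jarviniemi}.

Our first result gives almost maximal orders in every degree, with neither hypothesis. The price is a finite set of exceptional fields in each degree. In the remaining fields the result applies to every element that is not excluded for a trivial reason.

Our second topic is the image of the whole unit group $O_K^*$ in $(O_K/pO_K)^*$. Its size determines the degree of the ray class field of $K$ modulo $p$. Under GRH this has been studied for real quadratic fields \cite{roskam-unit,cky}, complex cubic fields \cite{kitaoka} and multiquadratic fields \cite{stadnik}. In general the group $(O_K/pO_K)^*$ is far from cyclic, and the image is small when a \emph{determinant} of discrete logarithms vanishes modulo a prime $q\mid p-1$. Hooley's treatment of large $q$ does not apply to such a condition. We handle all abelian fields, and all but finitely many fields in the families above.

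We stress what is not proved. We obtain a positive proportion of primes rather than almost all of them. Where exceptional fields occur we cannot identify them, and we obtain only upper densities. Moreover, two of our inputs, Theorems \ref{thm:qrh} and \ref{thm:hughes}, are quoted from preprints of 2026 which, as far as we know, have not been refereed.

We next fix notation and state the results. An outline of the method and the preliminaries come before the proofs.

\section{Notation and conventions}

The letters $p$ and $q$ denote primes, and $P^+(m)$ is the largest prime factor of $m$. For a set $A$ of primes we put $d_x(A)=|A\cap[1,x]|/\pi(x)$. Densities are limits of $d_x$, and $d(A)$ is the density of $A$ when it exists. We discard finitely many primes $p$ without comment. Implied constants may depend on the fields and algebraic numbers that have been fixed, but not on $p$, $q$, $x$ or $z$.

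Throughout, $K$ is a number field of degree $n\ge2$ with Galois closure $L$, and $G=\Gal(L/\Q)$. We call $K$ \emph{generic} if $n$ is prime, or if $n\ge5$ and $G$ is $A_n$ or $S_n$. We need two properties of generic fields.
\begin{itemize}
\item[(G1)] The representation of $G$ on $\{v\in\Q^n:\sum v_j=0\}$ is faithful and irreducible over $\Q$.
\item[(G2)] Every proper quotient of $G$ is abelian. Hence every irreducible character of $G$ of degree greater than one is faithful.
\end{itemize}
These are standard for $A_n$ and $S_n$. If $n$ is prime, then $G$ contains a cyclic group $P$ of order $n$, which already acts irreducibly. A non-trivial normal subgroup is transitive and so contains $P$. By the Frattini argument the corresponding quotient is a quotient of the cyclic group $N_G(P)/P$.

We call $\alpha\in K^*$ \emph{non-degenerate} if $\alpha^m\notin\Q$ for all $m\ge1$. If $K$ is generic, (G1) shows that the conjugates $\alpha_1,\dots,\alpha_n$ of such a number satisfy
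\begin{equation}\label{eq:relations}
\alpha_1^{e_1}\cdots\alpha_n^{e_n}\text{ is a root of unity}\quad\Longrightarrow\quad e_1=\dots=e_n.
\end{equation}

A \emph{reduction} of $\alpha$ modulo $p$ is a root in $\overline{\F}_p$ of its minimal polynomial. The order of a reduction of degree $k$ divides $f$, where
$$f=\begin{cases}2(p^n-1)/(p-1)&\text{if $k=n$ and $N(\alpha)=\pm1$},\\ p^k-1&\text{otherwise.}\end{cases}$$
The \emph{index} of the reduction is $f$ divided by the order.

For an automorphism $\sigma$ and $R=\sum r_jX^j\in\Z[X]$ we write $\beta^{R(\sigma)}=\prod\sigma^j(\beta)^{r_j}$. The $d$th cyclotomic polynomial is $\Phi_d$.

\section{Results}

We begin with reductions of arbitrary degree.

\begin{theorem}[Reductions of any degree]\label{thm:main}
For every $n\ge2$ there is $c(n)>0$ such that all but finitely many generic fields $K$ of degree $n$ have the following property.

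Let $\alpha\in K^*$ be non-degenerate and let $C$ be a conjugacy class of $G$. Then there is $h$ such that the primes $p$ with Frobenius class $C$, for which every reduction of $\alpha$ has index at most $h$, have upper density at least $c(n)$.
\end{theorem}

For example, in all but finitely many cubic fields, every non-degenerate $\alpha$ with $N(\alpha)\ne\pm1$ has order $\gg p^3$ modulo infinitely many inert primes $p$. Non-degeneracy is necessary here, since a number with a rational power has order $O(p)$.

\begin{corollary}[Equidistribution of linear recurrences]\label{cor:rec}
Let $K$ be a generic field of degree $n\ge3$ which is not one of the exceptions in Theorem \ref{thm:main}, and suppose that $G$ contains an $n$-cycle. Let $\alpha\in K^*$ be non-degenerate with $N(\alpha)\neq\pm1$. Let $(a_j)$ be a non-zero linearly recursive sequence of rationals whose characteristic polynomial is the minimal polynomial of $\alpha$, and let $T_p$ be its period modulo $p$. Then for $p$ in a set of positive upper density, and all $r\in\F_p$,
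$$|\{1\le j\le T_p:a_j\equiv r\pmod p\}|=\frac{T_p}{p}\left(1+O(p^{1-n/2})\right).$$
\end{corollary}

In \cite[Corollary 3.8]{jarviniemi} equidistribution is proved under GRH for $n\in\{4,6\}$, also subject to an exceptional field. That result covers a larger proportion of the inert primes, with a small power saving.

For quadratic numbers of norm $\pm1$ there are no exceptional fields, and we obtain the exact order.

\begin{theorem}[The quadratic case]\label{thm:quad}
Let $\alpha$ be a quadratic number of trace $t$ which is not a root of unity.
\begin{enumerate}
\item[(a)] If $N(\alpha)=-1$, then $\alpha$ has order $2(p+1)$ modulo a set of inert primes of positive lower density.
\item[(b)] If $N(\alpha)=1$ and none of $t+2$, $-3(t+2)$, $-3(t^2-4)$ is a rational square, then $\alpha$ has order $p+1$ modulo a set of inert primes of positive lower density.
\end{enumerate}
\end{theorem}

Under GRH such results are due to Roskam \cite{roskam-unit} and to Chen, Kitaoka and Yu \cite{cky}; see also \cite{chen}. Take $\alpha=(1+\sqrt5)/2$ in (a) and $-\alpha^2$ in (b). It follows that the Fibonacci sequence has period $2(p+1)$ for a positive proportion of primes, and that $F_{p+1}$ is the first Fibonacci number divisible by $p$ for a positive proportion of primes.

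We turn to unit groups. If $K$ has unit rank $r$ and $p$ splits completely, then the image of $O_K^*$ modulo $p$ has $O(p^r)$ elements.

\begin{theorem}[Units modulo split primes]\label{thm:units}
Let $K$ have unit rank $r\ge1$. Let $\mathcal P_h$ be the set of primes $p$ which split completely in $K$ and for which the image of $O_K^*$ in $(O_K/pO_K)^*$ has at least $(p-1)^r/h$ elements.
\begin{enumerate}
\item[(a)] If $K/\Q$ is abelian, then $\mathcal P_h$ has positive lower density for some $h$.
\item[(b)] For all but finitely many generic $K$ of a given degree, $\mathcal P_h$ has positive upper density for some $h$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Minimal ray class fields]\label{thm:ray}
Let $n\ge3$ be odd. For all but finitely many totally real fields $K$ of degree $n$ with $G=S_n$, there is a set of completely split primes $p$ of positive upper density such that $O_K^*$ maps onto
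$$\{v\in(O_K/pO_K)^*:N(v)=\pm1\}.$$
For these $p$ the ray class field of $K$ modulo $pO_K$ is $H(\zeta_p+\zeta_p^{-1})$, where $H$ is the Hilbert class field of $K$.
\end{theorem}

\section{Overview of the method}

\subsection{Reductions of any degree -- Theorem \ref{thm:main}}
As in Hooley's proof, we sort the primes $q$ that might divide the index by size. Let $z$ be a large constant and $\theta$ a small one.
\begin{itemize}
\item[(i)] The primes $q\le z$. These usually contribute a bounded factor.
\item[(ii)] The primes $z<q\le p^\theta$. We convert divisibility of the index by $q$ into a splitting condition and use a zero-free half-plane.
\item[(iii)] The primes $q>p^\theta$ dividing $p-1$. We restrict to those $p$ for which there are none.
\item[(iv)] The primes $q>p^\theta$ not dividing $p-1$. We use an interpolation determinant.
\end{itemize}
The conversion in (ii) extends to all degrees a device of Roskam \cite{roskam-quad}. The idea of pairing a zero-free strip with a restriction on $p-1$ comes from \cite{oai-artin}.

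The difficulty in (iii) is that the smooth shifted prime theorems available to us do not allow non-abelian Frobenius conditions. However, a given set of primes can correlate noticeably with only boundedly many Artin characters. Thus only finitely many generic fields are affected.

In (iv) we show that a large $q$ can rarely divide the indices of many independent numbers at once. The parts of $\alpha$ seen by a prime $q\nmid p-1$ are automatically independent for different generic fields. Again only finitely many fields are affected. This way of passing from many numbers to one follows \cite{gm,hb,jarviniemi}. It cannot replace (iii), because elements of different fields may have the same norm.

\subsection{Units -- Theorems \ref{thm:quad}, \ref{thm:units} and \ref{thm:ray}}
Here every relevant $q$ divides $p+1$ (Theorem \ref{thm:quad}) or $p-1$ (the other two), so step (iv) disappears. In step (ii) we cover the zero set of the determinant modulo $q$ by lines, each of which gives a splitting condition. The number of lines is a bounded power of $q$, which we can afford because $\theta$ may be as small as we like.

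\section{Preliminaries}

We quote three results.

\begin{theorem}[{\cite[Corollary 19.2]{liu}}]\label{thm:qrh}
There is an absolute constant $0<\delta\le1/2$ such that no Dedekind zeta function vanishes in $\Re s>1-\delta$.
\end{theorem}

This builds on \cite{oai-qrh}. Cureton and Thorner have also announced it, with $\delta=1/6000$; see \cite{fsw}.

\begin{theorem}[{\cite[Theorem 3]{hughes}}]\label{thm:hughes}
Put $\Lambda_w(m)=\prod_{q\le w}\frac{q}{q-1}1_{q\nmid m}$. There is an absolute constant $B_0$ with the following property. Fix $\nu\ne0$. Uniformly for multiplicative $g$ with $|g|\le1$ and for $(\log x)^{B_0}<w<\exp(\sqrt{\log x})$,
$$\sum_{p\le x}g(p+\nu)\log p=\sum_{m\le x}\Lambda_w(m)g(m+\nu)+O\left(x(\log x)^{-1/4}\right).$$
\end{theorem}

Terms with a non-positive argument of $g$ are omitted. The next statement is a special case of Philippon's zero estimate \cite{philippon}.

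\begin{theorem}\label{thm:zero}
Let $\Sigma\subset(\mathbb C^*)^e$ be a finite set containing the identity. Suppose that a non-zero polynomial of degree at most $D\ge1$ in each variable vanishes at all products of $e$ elements of $\Sigma$. Then there is a proper connected algebraic subgroup of $(\mathbb C^*)^e$ such that $\Sigma$ meets at most $e!D^e$ of its cosets.
\end{theorem}

Write $d_E$ for the absolute discriminant of $E$, and $\rd(E)=d_E^{1/[E:\Q]}$. The following consequence of Theorem \ref{thm:qrh} is standard; compare \cite{fsw}.

\begin{lemma}\label{lem:split}
Fix a number field $F$. For any finite extension $E/F$, the number of primes of $F$ of norm at most $x$ which split completely in $E$ is
$$\ll\frac{\pi(x)}{[E:F]}+x^{1-\delta}(1+\log\rd(E)),$$
uniformly in $E$.
\end{lemma}

\begin{proof}
Fix a smooth $\psi\ge0$ supported on $[1/4,2]$ with $\psi\ge1$ on $[1/2,1]$, and let $\widetilde\psi$ be its Mellin transform. For $y\ge8$ the explicit formula reads
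$$\sum_{\mathfrak a}\Lambda(\mathfrak a)\psi(N\mathfrak a/y)=\widetilde\psi(1)y-\sum_{\zeta_E(s)=0}\widetilde\psi(s)y^s.$$
There are $O(\log d_E+[E:\Q]\log(|T|+2))$ non-trivial zeros with $|\Im s-T|\le1$, and the trivial zeros contribute $O([E:\Q])$. Hence the right side is $\ll y+y^{1-\delta}(\log d_E+[E:\Q])$. By dyadic summation, $E$ has $\ll\pi(x)+x^{1-\delta}(\log d_E+[E:\Q])$ primes of norm at most $x$. Each prime of $F$ that we are counting accounts for $[E:F]$ of them.
\end{proof}

We use two facts about Kummer extensions. Let $W\subset L^*$ be finitely generated. First, every subfield $E$ of $L(\zeta_q,W^{1/q})$ has $\log\rd(E)\ll\log q$. This follows from \cite[Proposition 6]{serre}, since the Galois closure has degree $q^{O(1)}$ and is ramified only at $q$ and a fixed finite set. Second, if $W$ is torsion-free and $q$ is large, then
\begin{equation}\label{eq:kummer}
[L(\zeta_q):L]=q-1\quad\text{and}\quad W/W^q\hookrightarrow L(\zeta_q)^*/L(\zeta_q)^{*q}.
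\end{equation}
Indeed, $W$ has finite index in its saturation in $L^*$, and an element cannot become a $q$th power in an extension of degree prime to $q$.

From now on we put
$$\theta=\delta/n^2,\qquad\rho=\rho_{\mathrm{Dickman}}(1/\theta)>0,\qquad\cS^\pm=\{p:P^+(p\pm1)\le p^\theta\}.$$

\section{Smooth shifted primes in Chebotarev classes}

For $\cS^-$ and $M=1$ the next statement is proved in \cite{oai-pd}.

\begin{proposition}\label{prop:smooth}
If $(a,M)=1$, then each of the sets $\{p\in\cS^\pm:p\equiv a\pmod M\}$ has density $\rho/\phi(M)$.
\end{proposition}

\begin{proof}
Let $\nu=\pm1$ and $y=x^\theta$, and let $g$ be the indicator of the $y$-smooth integers. By the continuity of Dickman's function it suffices to prove that
\begin{equation}\label{eq:smooth}
\sum_{p\le x,\ p\equiv a\,(M)}g(p+\nu)\log p=\frac{\rho x}{\phi(M)}+o(x).
\end{equation}

The indicator of a residue class is a finite linear combination of multiplicative functions bounded by one. To see this, we may assume that the modulus is a power of a prime $\ell$. The class is then described by a condition on $v_\ell(m)$ and by characters evaluated at $m/\ell^{v_\ell(m)}$. The indicator of a condition on $v_\ell(m)$ is either multiplicative or one minus a multiplicative function.

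By Theorem \ref{thm:hughes} with $w=(\log x)^{B_0+1}$, the left side of \eqref{eq:smooth} is therefore
$$\sum_{m\le x,\ m\equiv a\,(M)}\Lambda_w(m)\sum_{b\mid m+\nu}\mu(b)+o(x),$$
where $b$ is restricted to integers with no prime factor up to $y$. Fix a small $\epsilon>0$. By the fundamental lemma of the sieve, each $b\le x^{1-\epsilon}$ contributes $(1+o(1))\mu(b)x/(b\phi(M))$, uniformly in $b$. Note that $\sum_{b\le x}1/b\ll1$.

For $b>x^{1-\epsilon}$ write $m+\nu=bc$, so that $c\le2x^\epsilon$. Given $c$, an upper bound sieve leaves $\ll x/(\phi(c)\log x\log w)$ values of $b$ with $\Lambda_w(bc-\nu)\ne0$. As $\Lambda_w\ll\log w$, these terms contribute $O(\epsilon x)$ in total.

The same decomposition of $\sum_{m\le x}g(m)=(\rho+o(1))x$ shows that $\sum_{b\le x^{1-\epsilon}}\mu(b)/b=\rho+O(\epsilon)+o(1)$. Letting $\epsilon\to0$ gives \eqref{eq:smooth}.
\end{proof}

Fix $M\ge1$ and let $\cS_M=\{p\in\cS^-:p\equiv-1\pmod M\}$. We take $M=1$ except in the proof of Theorem \ref{thm:ray}. For a Galois extension $E/\Q$ put
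$$e_E(x)=\sum_{\chi(1)>1}\Big|\frac1{\pi(x)}\sum_{p\le x,\ p\in\cS_M}\chi(\Frob_p)\Big|^2,$$
where $\chi$ runs over the irreducible characters of $\Gal(E/\Q)$. We regard these as characters of $\Gal(\overline\Q/\Q)$.

\begin{lemma}\label{lem:bessel}
\textup{(a)} If $C\subset\Gal(E/\Q)$ is a union of conjugacy classes, then
$$\big|d_x(p\in\cS_M:\Frob_p\in C)-\rho\, d(p\equiv-1\ (M):\Frob_p\in C)\big|\le\sqrt{e_E(x)}+o(1).$$
\textup{(b)} If no two of $E_1,\dots,E_t$ share an irreducible character of degree greater than one, then $\sum_ie_{E_i}(x)\le1+o(1)$.
\end{lemma}

\begin{proof}
Write $1_C=\sum c_\chi\chi$, so that $\sum|c_\chi|^2\le1$. By the Kronecker--Weber theorem, the terms with $\chi(1)=1$ form a periodic function of $p$. By Proposition \ref{prop:smooth}, its sum over $\cS_M$ is $\rho$ times its sum over all $p\equiv-1\pmod M$, up to $o(\pi(x))$. The other terms have mean zero on this progression by the Chebotarev density theorem. On $\cS_M$ they contribute at most $\sqrt{e_E(x)}$ by Cauchy--Schwarz. This proves (a).

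Distinct irreducible characters are asymptotically orthonormal as functions on the primes up to $x$, again by Chebotarev. So (b) is Bessel's inequality for the indicator of $\cS_M$.
\end{proof}

\section{Reductions of any degree -- Proof of Theorem \ref{thm:main}}

Let $K$ be generic and let $\alpha\in K^*$ be non-degenerate. Let $\fP\mid p$ be a prime of $L$, or of a larger Galois field, with Frobenius $\sigma$. The reductions of $\alpha$ are the images modulo $\fP$ of its conjugates $\alpha_j$. The degree $k$ of such an image is the length of the $\sigma$-orbit of $\alpha_j$.

Suppose that a prime $q>n$ divides the index of this reduction. Let $d\mid k$ be the order of $p$ modulo $q$, so that $q\mid\Phi_d(p)$, and put
\begin{equation}\label{eq:beta}
\Psi=(X^k-1)/\Phi_d,\qquad\beta=\alpha_j^{\Psi(\sigma)}.
\end{equation}
Since $\sigma$ acts modulo $\fP$ as the $p$th power, we have
\begin{equation}\label{eq:power}
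\beta^{\Phi_d(\sigma)}=1,\qquad\beta^{\Phi_d(p)/q}\equiv1\pmod\fP.
\end{equation}

The numbers $\sigma^i(\beta)$, $0\le i<\phi(d)$, are multiplicatively independent. Indeed, a relation between them gives a multiple of $\Psi$ of degree less than $k$ whose coefficients are the exponents of a relation as in \eqref{eq:relations}. If $k<n$, some exponent is zero, so all are. If $d\ge2$, then $\Psi(1)=0$, so the exponents sum to zero and again all vanish. In the remaining case $k=n$ and $d=1$ we have $\beta=N(\alpha)$. This is not $\pm1$, because a prime $q>n$ cannot divide both $p-1$ and $2(p^n-1)/(p-1)$.

\subsection{The primes $z<q\le p^\theta$}

\begin{lemma}\label{lem:medium}
For large $z$, the primes $p$ for which the index of some reduction of $\alpha$ has a prime factor in $(z,p^\theta]$ have upper density $O(1/z)$.
\end{lemma}

\begin{proof}
We may fix $\sigma\in G$, $j$ and $d$, and hence $\beta$. Let $F$ be the fixed field of $\sigma$ and let $s$ be the order of $\sigma$. Fix also $q>z$ and the residue $r$ of $p$ modulo $q$. As $\Phi_d(r)\equiv0\pmod q$, there are at most $n$ choices for $r$.

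Choose $R\in\Z[X]$ of degree $\phi(d)-1$ with $(X-r)R\equiv\Phi_d\pmod q$. Put $\gamma=\beta^{R(\sigma)}$ and $E=L(\zeta_q,b)$, where $b^q=\gamma$. By \eqref{eq:kummer}, the group $A=\Gal(E/L(\zeta_q))$ has order $q$. Moreover $\sigma(\gamma)/\gamma^r$ is a $q$th power in $L$, so $E/F$ is Galois, with
$$\Gal(E/F)/A=\langle\sigma\rangle\times(\Z/q\Z)^*.$$

A lift of $(\sigma,r)$ to $E$ sends $\zeta_q$ to $\zeta_q^r$ and $b$ to $b^r\xi$ for some $\xi\in L(\zeta_q)$. It therefore commutes with $A$. The element $(\sigma,r)$ has order $s$, which is prime to $q$, so it has exactly one lift $\tau$ of order $s$. Every conjugate of $\tau$ is such a lift. Hence $\tau$ is central.

Suppose that \eqref{eq:power} holds. Then $q\mid N\fP-1$, and $\gamma$ is congruent to a power of $\beta$, hence to a $q$th power, modulo $\fP$. Thus $\fP$ splits completely in $E$. The prime $\fP\cap F$ has norm $p$, and its Frobenius in $\Gal(E/F)$ is a lift of $(\sigma,r)$ of order $s$. So this Frobenius is $\tau$, and $\fP\cap F$ splits completely in the fixed field of $\tau$. That field has degree $q(q-1)$ over $F$.

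By Lemma \ref{lem:split}, the number of such $p\le x$ is $\ll\pi(x)/q^2+x^{1-\delta}\log q$. Summing over $z<q\le x^\theta$ proves the lemma, as $\theta<\delta$.
\end{proof}

\subsection{The primes $q>p^\theta$}

For $\phi(d)=1$ the next proposition is the bound of Matthews \cite{matthews}. What matters for us is the factor $1/\phi(d)$ in the exponent. The proof combines the idea of Gallagher's larger sieve \cite{gallagher} with an interpolation determinant of the kind used by Laurent \cite{laurent}.

\begin{proposition}\label{prop:det}
Let $E/\Q$ be Galois, $\sigma\in\Gal(E/\Q)$, $d\ge1$ and $e=\phi(d)$. Let $\beta_1,\dots,\beta_N\in E^*$ satisfy $\beta_l^{\Phi_d(\sigma)}=1$, and suppose that the $eN$ numbers $\sigma^i(\beta_l)$, $0\le i<e$, are multiplicatively independent. For $Y\ge1$, consider the primes $p$ that have a divisor $\fP$ with Frobenius $\sigma$ modulo which $\beta_1,\dots,\beta_N$ generate a group of order at most $Y$. The number of such $p$ is
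$$\ll Y^{(1+1/N)/e}.$$
\end{proposition}

\begin{proof}
Let $\Gamma$ be the group with basis $\sigma^i(\beta_l)$. Through $\sigma$ it is a free module over the domain $\Z[X]/(\Phi_d)$. Embed it in $(\mathbb C^*)^e$ by
$$\iota(\gamma)=(\gamma,\sigma\gamma,\dots,\sigma^{e-1}\gamma).$$
A non-trivial character of $(\mathbb C^*)^e$ acts on $\iota(\Gamma)$ as a non-zero element of this domain, hence injectively. So distinct points of $\iota(\Gamma)$ lie in distinct cosets of any proper algebraic subgroup.

Put $D=\lceil(2Y)^{1/e}\rceil$ and $J=D^e$. Choose an integer $S\ll D^{1/N}$ with $S^{eN}>e!D^e$. Let $\Sigma$ be the image under $\iota$ of the elements of $\Gamma$ with exponents in $[0,S)$. By Theorem \ref{thm:zero}, no non-zero polynomial of degree less than $D$ in each variable vanishes on all products of $e$ elements of $\Sigma$. Hence there are $\gamma_1,\dots,\gamma_J\in\Gamma$, with exponents in $[0,eS)$, such that
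$$\Delta=\det\big(\iota(\gamma_u)^{\mathbf m}\big)_{1\le u\le J,\ \mathbf m\in\{0,\dots,D-1\}^e}\ne0.$$

Each entry is an element of $\Gamma$ with exponents $O(SD)$. Fix a positive integer $b$ whose products with the basis elements and their inverses are integral. For a suitable constant $c\in\mathbb N$, the number $b^{cJSD}\Delta$ is a non-zero algebraic integer whose conjugates have size at most $\exp(O(JSD))$. Taking its norm gives
\begin{equation}\label{eq:height}
\sum_{\fP\nmid b}v_\fP(\Delta)\ll JSD.
\end{equation}

Let $\fP\nmid b$ be as in the statement. Since $\sigma\gamma\equiv\gamma^p$, the image of $\Gamma$ modulo $\fP$ has at most $Y$ elements, and $\gamma\bmod\fP$ determines $\iota(\gamma)\bmod\fP$. The matrix therefore has at most $Y\le J/2$ distinct rows modulo $\fP$. Subtracting congruent rows shows that $v_\fP(\Delta)\ge J/2$. By \eqref{eq:height} there are $O(SD)=O(D^{1+1/N})$ such primes.
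\end{proof}

Let $B(\alpha)$ be the set of $p$ for which the index of some reduction of $\alpha$ has a prime factor $q>p^\theta$ with $q\nmid p-1$.

\begin{lemma}\label{lem:pool}
There is $R_n$, depending only on $n$, with the following property. Let $K_1,\dots,K_t$ be generic fields of degree $n$ with distinct Galois closures, and let $\alpha^{(l)}\in K_l^*$ be non-degenerate. Then
$$\sum_{l=1}^td_x\big(B(\alpha^{(l)})\big)\le R_n+o(1).$$
\end{lemma}

\begin{proof}
Put $N=\lceil n/\theta\rceil$ and $R_n=Nn^2/\theta$. It suffices to show that the primes lying in more than $R_n$ of the sets have density zero.

Let $p$ be such a prime. The relevant $q$ divide $\prod_{k\le n}(p^k-1)<p^{n^2}$, so there are at most $n^2/\theta$ of them. Thus one $q$ serves for $N$ values of $l$, say $l=1,\dots,N$. Let $d\ge2$ be the order of $p$ modulo $q$, and let $e=\phi(d)$. Let $E$ be the compositum of the Galois closures, and let $\fP\mid p$ be a prime of $E$ with Frobenius $\sigma$. Formula \eqref{eq:beta} gives $\beta_1,\dots,\beta_N$ satisfying \eqref{eq:power}. There are finitely many possibilities for $(\sigma,d,\beta_1,\dots,\beta_N)$, and we fix one.

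Let $V_l\subset E^*\otimes\Q$ be spanned by the quotients of conjugates of $\alpha^{(l)}$. It contains the conjugates of $\beta_l$, because $\Psi(1)=0$. By (G1) the $V_l$ are irreducible representations of $\Gal(E/\Q)$ with distinct kernels, so their sum is direct. We saw above that for each $l$ the numbers $\sigma^i(\beta_l)$, $0\le i<e$, are independent. Hence all $eN$ of them are.

By \eqref{eq:power}, the $\beta_l$ generate modulo $\fP$ a group of order at most $\Phi_d(p)/q\ll p^{e-\theta}$. By Proposition \ref{prop:det}, this happens for $\ll x^{(e-\theta)(1+1/N)/e}$ primes $p\le x$. The exponent is less than one, since $N\theta\ge e$.
\end{proof}

\subsection{Conclusion}

Put $\kappa=\rho/n!$ and $\eta=(\kappa/4)^2$. Call a generic field $K$ of degree $n$ \emph{exceptional} if it contains a non-degenerate $\alpha$ with
$$\liminf_{x\to\infty}\big(e_L(x)+d_x(B(\alpha))\big)>\eta.$$
Take $t$ exceptional fields with distinct Galois closures. By (G2) no two of the closures share an irreducible character of degree greater than one. Lemmas \ref{lem:bessel}(b) and \ref{lem:pool} give $t\eta\le1+R_n$. So there are only finitely many exceptional fields.

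Let $K$ be non-exceptional, and fix $\alpha$ and $C$. There is a sequence $x\to\infty$ along which both $e_L(x)$ and $d_x(B(\alpha))$ are at most $\eta+o(1)$. By Lemma \ref{lem:bessel}(a), the primes $p\in\cS^-\setminus B(\alpha)$ with Frobenius class $C$ have upper density at least
$$\kappa-\sqrt\eta-\eta\ge\kappa/2.$$
For these $p$ no index has a prime factor above $p^\theta$.

By Lemma \ref{lem:medium} we may choose $z$ so that, outside a set of upper density at most $\kappa/8$, no index has a prime factor in $(z,p^\theta]$. We then choose $v$ so large that the primes with $q^v\mid p^{n!}-1$ for some $q\le z$ have density at most $\kappa/8$. For the remaining primes every index divides $h=\prod_{q\le z}q^v$. The theorem follows with $c(n)=\kappa/4$. \qed

\section{The quadratic case -- Proof of Theorem \ref{thm:quad}}

Here $n=2$ and $\alpha$ is non-degenerate. Let $D$ be the discriminant of $K=\Q(\alpha)$, and let $p$ be inert.

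We first deal with the prime $2$. In case (a) we have $\alpha^{p+1}\equiv-1$, so the order of $\alpha$ contains the full power of $2$ in $2(p+1)$. In case (b) we have $\alpha\equiv(1+\alpha)^{1-p}$ and $N(1+\alpha)=t+2$, so
$$\alpha^{(p+1)/2}\equiv\Big(\frac{t+2}p\Big).$$
Thus the order contains the full power of $2$ in $p+1$ if this symbol is $-1$.

Let $z\ge3/\rho$ be a large integer, in particular larger than the primes occurring in $D$ and $t+2$ in case (b), and in $D$ in case (a). Put $M=8\prod_{2<q\le z}q$. Under our hypotheses the conditions
$$\Big(\frac Dp\Big)=-1,\qquad\Big(\frac{-3}p\Big)=1,\qquad\text{and in case (b)}\quad\Big(\frac{t+2}p\Big)=-1$$
are compatible; note that $D>0$ in case (a). So they hold on some reduced class $a$ modulo $M$. If $a\equiv-1$ modulo a prime $5\le q\le z$, we change this component of $a$ to $-4$, which preserves all quadratic symbols. Then for $p\equiv a\pmod M$ no odd prime $q\le z$ divides $p+1$.

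By Proposition \ref{prop:smooth}, the primes $p\in\cS^+$ in this class have density $\rho/\phi(M)$. By Lemma \ref{lem:medium}, there is $z'$ such that those whose index has a prime factor above $z'$ have upper density at most $\rho/(3\phi(M))$.

Finally let $z<q\le z'$. If $q$ divides the index, the proof of Lemma \ref{lem:medium} determines the Frobenius of $p$ in $E=K(\zeta_q,\beta^{1/q})$ uniquely, where $\beta=\sigma(\alpha)/\alpha$. We have $K\subset\Q(\zeta_M)$, and $[\Q(\zeta_{qM}):K]$ is prime to $q$. Hence $[E(\zeta_M):\Q]=q(q-1)\phi(M)$. By Chebotarev, these $q$ remove from our class a set of density at most
$$\frac1{\phi(M)}\sum_{q>z}\frac1{q(q-1)}\le\frac1{z\phi(M)}\le\frac\rho{3\phi(M)}.$$
The remaining primes have positive lower density, and for them the order is as claimed. \qed

\section{Units -- Proof of Theorems \ref{thm:units} and \ref{thm:ray}}

\subsection{Almost maximal image}

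Let $u_1,\dots,u_r$ be fundamental units, let $\sigma_1,\dots,\sigma_n$ be the embeddings of $K$ in $L\subset\mathbb C$, and let $\omega$ be the number of roots of unity in $L$. The group $W$ generated by $2^\omega$ and the $\sigma_j(u_i)^\omega$ is torsion-free. Let $w_1,\dots,w_m$ be a basis, so that $2\le m\le n^2$, and write $\sigma_j(u_i)^\omega=\prod_lw_l^{a_{ijl}}$.

Number the embeddings so that the first $r$ give distinct infinite places, and put
$$\Delta(X_1,\dots,X_m)=\det\Big(\sum_la_{ijl}X_l\Big)_{i,j\le r}.$$
This homogeneous polynomial is non-zero, since its value at $X_l=\log|w_l|$ is a non-zero multiple of the regulator.

Let $p$ split completely in $L$, and choose $\fP\mid p$. Let $\lambda\in(\Z/(p-1)\Z)^m$ be the vector of discrete logarithms of the $w_l$ modulo $\fP$, and put $g_p=\gcd(\Delta(\lambda),p-1)$. The maps $\sigma_j\bmod\fP$ identify $(O_K/pO_K)^*$ with $(\Z/(p-1)\Z)^n$. The projection of the image of $O_K^*$ to the first $r$ coordinates contains all multiples of $\Delta(\lambda)$. Hence the image has at least $((p-1)/g_p)^r$ elements.

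\begin{lemma}\label{lem:cone}
For large $z$, the completely split primes $p\in\cS^-$ for which $g_p$ has a prime factor above $z$ have upper density $O(1/z)$.
\end{lemma}

\begin{proof}
For large $q$ the polynomial $\Delta$ is non-zero modulo $q$, so it has $O(q^{m-1})$ zeros in $\F_q^m$. By homogeneity they are covered by $O(q^{m-2})$ lines through the origin.

Suppose that $q\mid p-1$ and that $\lambda\bmod q$ lies on a given line. Then $\prod w_l^{v_l}$ is a $q$th power modulo $\fP$ for every $v$ orthogonal to the line. So $\fP$ splits completely in the field obtained from $L(\zeta_q)$ by adjoining the $q$th roots of these products. By \eqref{eq:kummer}, this field has degree $(q-1)q^{m-1}$ over $L$. Lemma \ref{lem:split} bounds the number of $p\le x$ in question by
$$\ll\sum_{z<q\le x^\theta}q^{m-2}\Big(\frac{\pi(x)}{q^m}+x^{1-\delta}\log q\Big)\ll\frac{\pi(x)}z+x^{1-\delta+(m-1)\theta}\log x.$$
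Since $(m-1)\theta<\delta$, the last term is $o(\pi(x))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:units}]
If $K$ is abelian, the completely split primes in $\cS^-$ have density $\rho/n$ by Proposition \ref{prop:smooth}. For all but finitely many generic $K$ of degree $n$ we have $\liminf e_L(x)\le(\rho/(2\,n!))^2$, by (G2) and Lemma \ref{lem:bessel}(b). These primes then have positive upper density by Lemma \ref{lem:bessel}(a).

In either case, remove the primes of Lemma \ref{lem:cone} for a large $z$. Then remove those with $q^v\mid p-1$ for some $q\le z$, with $v$ large. We lose an arbitrarily small upper density, and $g_p$ is bounded on what remains.
\end{proof}

\subsection{Maximal image}

Let $K$ be totally real of odd degree $n\ge3$ with $G=S_n$. Then $O_K^*=\{\pm1\}\times U$, where $U\cong\Z^{n-1}$ is the group of units of norm one. We take $u_1,\dots,u_{n-1}$ above to be a basis of $U$. Put $B=n!\,2^{(n-1)^2}$, fix an integer $z\ge8B/\rho$, and let $M$ be the product of the odd primes up to $z$. These parameters depend only on $n$.

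For $q\nmid n$ let $V_q=\{v\in\F_q^n:\sum v_j=0\}$. This is an absolutely irreducible $S_n$-module, with dual $V_q^\vee=\F_q^n/\langle(1,\dots,1)\rangle$. If $p$ splits completely and $q\mid p-1$, the discrete logarithms of the $\sigma_j(u)$ modulo $\fP$ define a linear map
$$T_q(p)\colon U/U^q\to V_q$$
between spaces of dimension $n-1$. Its invertibility does not depend on the choices made. If $T_q(p)$ is invertible for every $q\mid p-1$, then $U$ maps onto the elements of norm one modulo $p$. As $N(-1)=-1$, this gives the required surjectivity.

\begin{lemma}\label{lem:full}
Let $F_2=L$, and let $F_q=L(\zeta_{qM})$ for $q>z$. For these $q$, let $L_q$ be obtained from $F_q$ by adjoining the $q$th roots of all $\sigma_j(u)$, $u\in U$. Then the Kummer pairing gives $\Gal(L_q/F_q)\cong\Hom(U/U^q,V_q)$.
\end{lemma}

\begin{proof}
We must show that the map
$$(U/U^q)\otimes V_q^\vee\to F_q^*/F_q^{*q},\qquad u\otimes\mathbf e_j\mapsto\sigma_j(u),$$
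is injective. It is Galois equivariant when the action on the left is through $S_n$ on the second factor. By absolute irreducibility, the kernel is $U'\otimes V_q^\vee$ for a subspace $U'$. So it suffices to show that a unit $u\in U$ which is a $q$th power in $F_q$ lies in $U^q$.

If $q>z$, then $[F_q:K]$ is prime to $q$, so $u$ is a $q$th power in $K$. Its $q$th root is a unit of norm one. If $q=2$, the only quadratic extension of $K$ in $L$ is $K(\sqrt{d_K})$. Thus $u=c\gamma^2$ with $c\in\{1,d_K\}$ and $\gamma\in K$. Taking norms shows that $c^n$ is a rational square, and hence so is $c$. Therefore $u$ is the square of a unit, which has norm one after a change of sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ray}]
Put $\mathcal G=\Gal(L_2/\Q)$ and $A=\Gal(L_2/L)\cong V_2^{n-1}$, so that $|\mathcal G|=B$. Let $\mathcal N$ be a normal subgroup of $\mathcal G$ not contained in $A$. Its image in $S_n$ contains $A_n$. Since $V_2$ is irreducible under $S_n$ and $A_n$ acts on it non-trivially, we have $[\mathcal N,A]=A$. Hence $\mathcal N\supset A$, and $\mathcal G/\mathcal N$ has order at most two.

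This has two consequences. First, $A\subset[\mathcal G,\mathcal G]$, so $L_2\cap\Q(\zeta_M)$ lies in the real field $L$. Second, every non-abelian Galois subfield of $L_2$ contains $L$.

Suppose that the fields $L_2$ and $L_2'$ attached to $K$ and $K'$ share an irreducible character of degree greater than one. The field cut out by it contains $L'$, so $L'\subset L_2$. Then $L\subset L'$, and so $L=L'$. Thus Lemma \ref{lem:bessel}(b) applies to fields with distinct Galois closures. With $\kappa=\rho/(B\phi(M))$, it shows that
$$\liminf_{x\to\infty}e_{L_2}(x)\le(\kappa/4)^2$$
for all but finitely many $K$. Fix such a $K$.

Let $C\subset A$ correspond to the invertible maps in Lemma \ref{lem:full}. It is non-empty and stable under conjugation. By the first consequence above, the conditions $\Frob_p\in C$ and $p\equiv-1\pmod M$ are compatible, so together they have density at least $1/(B\phi(M))$. By Lemma \ref{lem:bessel}(a), the primes $p\in\cS_M$ with $\Frob_p\in C$ have upper density at least $3\kappa/4$. These primes split completely, $T_2(p)$ is invertible, and no odd $q\le z$ divides $p-1$.

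If $T_q(p)$ is singular, then $q\mid g_p$. By Lemma \ref{lem:cone} we may therefore choose $z'$ so that the primes $q>z'$ cost an upper density of at most $\kappa/4$.

Let $z<q\le z'$. The completely split primes with $p\equiv-1\pmod M$ and $p\equiv1\pmod q$ have density at most $1/((q-1)\phi(M))$. Their Frobenius elements in $L_q$ fill a coset of $\Gal(L_q/F_q)$. By Lemma \ref{lem:full} and Chebotarev, the proportion with $T_q(p)$ singular equals the proportion of singular matrices, which is at most $\sum_{j\ge1}q^{-j}=1/(q-1)$. These $q$ cost at most
$$\frac1{\phi(M)}\sum_{q>z}\frac1{(q-1)^2}\le\frac2{z\phi(M)}\le\frac\kappa4.$$
So the surjectivity holds on a set of upper density at least $\kappa/4$.

For such $p$ the units have index $(p-1)/2$ in $(O_K/pO_K)^*$, so the ray class field has degree $(p-1)/2$ over $H$. It contains $H(\zeta_p+\zeta_p^{-1})$, which has the same degree because $p$ is unramified in $H$.
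\end{proof}

\section{Equidistribution of linear recurrences modulo primes}

We prove Corollary \ref{cor:rec} by the usual Gauss sum argument; see \cite[Chapter 8]{ln}. Apply Theorem \ref{thm:main} to a class of $n$-cycles. For the resulting primes we have $a_j\equiv\operatorname{Tr}(cy^j)\pmod p$. Here $y\in\F_{p^n}$ is a reduction of $\alpha$, and $c\ne0$ once $p$ is large. The period $T_p$ is the order of $y$, so $T_p\ge(p^n-1)/h$.

Expanding the indicator of $\langle y\rangle$ in multiplicative characters shows that for $b\in\F_p^*$,
$$\Big|\sum_{j=1}^{T_p}\exp\big(2\pi i\operatorname{Tr}(bcy^j)/p\big)\Big|\le p^{n/2}.$$
By orthogonality, each residue occurs $T_p/p+O(p^{n/2})$ times in a period. Since $T_p/p\gg p^{n-1}$, the corollary follows. \qed

\begin{remark}
The exceptional fields arise only from Lemmas \ref{lem:bessel}(b) and \ref{lem:pool}. These bound the number of fields that behave badly at a given scale $x$, but allow different fields to do so at different scales. This is why we obtain upper densities. A version of Proposition \ref{prop:smooth} for arbitrary Chebotarev classes would remove all exceptions from Theorems \ref{thm:units} and \ref{thm:ray}, and would give lower densities there. For Theorem \ref{thm:main} one would also need to control $B(\alpha)$ for a single $\alpha$, which we cannot do even under GRH.
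\end{remark}

\begin{thebibliography}{99}
\bibitem{chen} Y.-M. J. Chen, \emph{On primitive roots of one-dimensional tori}, J. Number Theory 93 (2002).
\bibitem{cky} Y.-M. J. Chen, Y. Kitaoka and J. Yu, \emph{Distribution of units of real quadratic number fields}, Nagoya Math. J. 158 (2000).
\bibitem{fsw} C. Frei, E. Sofos and M. Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.
\bibitem{gallagher} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).
\bibitem{gm} R. Gupta and M. R. Murty, \emph{A remark on Artin's conjecture}, Invent. Math. 78 (1984).
\bibitem{hb} D. R. Heath-Brown, \emph{Artin's conjecture for primitive roots}, Quart. J. Math. Oxford 37 (1986).
\bibitem{hooley} C. Hooley, \emph{On Artin's conjecture}, J. Reine Angew. Math. 225 (1967).
\bibitem{hughes} S. D. Hughes, \emph{Two-point Chowla and multiplicative functions at shifted primes}, arXiv:2612.15815.
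\bibitem{jarviniemi} O. J\"arviniemi, \emph{Orders of algebraic numbers in finite fields}, arXiv preprint, June 2021.
\bibitem{kitaoka} Y. Kitaoka, \emph{Distribution of units of a cubic field with negative discriminant}, J. Number Theory 91 (2001).
\bibitem{laurent} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque 198--200 (1991).
\bibitem{ln} R. Lidl and H. Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge University Press, 1997.
\bibitem{liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.
\bibitem{matthews} C. R. Matthews, \emph{Counting points modulo $p$ for some finitely generated subgroups of algebraic groups}, Bull. London Math. Soc. 14 (1982).
\bibitem{oai-pd} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, September 2026, github.com/openai/math.
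\bibitem{oai-qrh} OpenAI, \emph{The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$}, preprint, September 2026, same repository.
\bibitem{oai-artin} OpenAI, \emph{Primitive roots for every admissible integer base}, preprint, October 2026, same repository.
\bibitem{philippon} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986).
\bibitem{roskam-unit} H. Roskam, \emph{A quadratic analogue of Artin's conjecture on primitive roots}, J. Number Theory 81 (2000).
\bibitem{roskam-rec} H. Roskam, \emph{Prime divisors of linear recurrences and Artin's primitive root conjecture for number fields}, J. Th\'eor. Nombres Bordeaux 13 (2001).
\bibitem{roskam-quad} H. Roskam, \emph{Artin's primitive root conjecture for quadratic fields}, J. Th\'eor. Nombres Bordeaux 14 (2002).
\bibitem{serre} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981).
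\bibitem{stadnik} M. E. Stadnik, \emph{A multiquadratic field generalization of Artin's conjecture}, J. Number Theory 170 (2017).
\end{thebibliography}

\end{document}
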